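\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ep}{\varepsilon}
\newcommand{\hmu}{\hat{\mu}}
\newcommand{\hPi}{\hat{\Pi}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\myStep}[1]{\medskip\noindent{\bf Step #1}.}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

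\title{The structure of chaotic attractors of piecewise-linear continuous maps: positive Lyapunov exponents and SRB measures.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For piecewise-linear continuous maps on $\R^N$, chaos is usually diagnosed by computing a positive Lyapunov exponent from an arbitrary initial point. The known theorems that turn this diagnosis into an attractor with well-defined statistics assume uniform hyperbolicity or uniform expansion. This paper removes that assumption. For every piecewise-linear homeomorphism of the plane, and for the area-contracting border-collision normal form in any dimension outside countably many algebraic hypersurfaces of parameters, Lebesgue almost every bounded orbit with a positive upper Lyapunov exponent belongs to the basin of a hyperbolic Sinai--Ruelle--Bowen (SRB) measure. Its exponent converges to the entropy of this measure, and in a bounded region finitely many measures account for all exponents above any positive threshold. Behind these results is one criterion, valid for all piecewise-linear continuous maps and any number of unstable directions, which is a piecewise-linear counterpart of Viana's conjecture. The proof follows the conditional distribution of an orbit given its symbolic itinerary.
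\end{abstract}

%=====================================================================
\section{Introduction}
\label{sec:intro}

The subject of this paper is the chaotic dynamics of piecewise-linear continuous maps on $\R^N$. The principal example has two pieces:
\begin{equation}
f(x) = \begin{cases} A_L x + B, & e_1^{\sf T} x \le 0, \\ A_R x + B, & e_1^{\sf T} x \ge 0, \end{cases}
\label{eq:f}
\end{equation}
where the matrices $A_L$ and $A_R$ differ only in their first columns. Such maps govern border-collision bifurcations, and so appear in models of power converters, friction oscillators and business cycles \cite{DiBu08,Si16}. If $B = \pm e_1$ and the last $N-1$ columns of both matrices are $e_1,\ldots,e_{N-1}$, then (\ref{eq:f}) is the {\em border-collision normal form}. Its $2N$ parameters are the entries of the first columns. In two dimensions
\begin{equation}
A_L = \begin{bmatrix} \tau_L & 1 \\ -\delta_L & 0 \end{bmatrix}, \qquad
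A_R = \begin{bmatrix} \tau_R & 1 \\ -\delta_R & 0 \end{bmatrix},
\label{eq:2d}
\end{equation}
and the choice $\tau_L = -\tau_R$, $\delta_L = \delta_R$ gives the Lozi family.

Bifurcation diagrams of (\ref{eq:f}) show mode-locking regions, where there is a stable periodic solution, interspersed with regions that are labelled chaotic because a computed Lyapunov exponent is positive. The former can be analysed by linear algebra \cite{Si17}. The latter are much less well understood. For instance Simpson \cite{Si18} showed that near a shrinking point of a mode-locking region the dynamics is approximated by skew sawtooth circle maps, and that in some sectors of parameter space these maps are non-invertible and can be chaotic. An approximation cannot tell us whether the $N$-dimensional map has a chaotic attractor that typical orbits sample with definite statistics, nor whether the computed exponent converges. The same issue arises for the `robust chaos' of \cite{BaYo98} wherever it has only been observed numerically.

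The accepted way to settle such questions is to construct an SRB measure. For maps like (\ref{eq:f}) this has been done under uniform hyperbolicity \cite{CoLe84,Yo85,Pe92,Sa92} and under uniform expansion \cite{Bu99,Ts01}. Proofs of robust chaos in the normal form likewise rest on invariant expanding cones \cite{GlSi22,GhSi24}. Cones need not exist, and when they do they must be found anew in each parameter region.

For smooth maps, Viana \cite{Vi98} conjectured that non-zero Lyapunov exponents at Lebesgue almost every point suffice for the existence of an SRB measure. An earlier result of this kind for unimodal maps is due to Keller \cite{Ke90}. Burguet \cite{Bu24} proved that for $C^\infty$ surface diffeomorphisms almost every point with a positive upper exponent is in the basin of an SRB measure; see also \cite{BuCr22,ClLu22}. Ben Ovadia and Burguet \cite{BeBu25} extended this to $C^\infty$ diffeomorphisms in any dimension, using a strengthened notion of non-zero exponent. The results of \cite{Bu24,BeBu25} rely on Yomdin theory and lose strength as the smoothness decreases. They do not apply to (\ref{eq:f}), which is not differentiable and often not invertible.

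Here we prove the piecewise-linear counterpart of these theorems, with no cone, trapping region or Markov partition. The general result is Theorem \ref{th:main}. One consequence is that for (\ref{eq:2d}) with any parameter values satisfying $\delta_L \delta_R > 0$, almost every bounded orbit with a positive upper exponent is governed by an SRB measure. The same holds in $N$ dimensions for area-contracting maps with generic parameter values.

The idea of the proof is as follows. Choose an initial point at random and reveal its symbolic itinerary one symbol at a time. The conditional distribution of the current point is then a log-concave measure on a convex set, and it evolves as a Markov chain. Expansion forces the symbols to carry information, so the convex sets must often be large, and a stationary limit of the chain contains an SRB measure. This chain is the filter of Blackwell \cite{Bl57}. It can also be seen as a compactified version of the Markov extensions of Hofbauer \cite{Ho79} used in \cite{Ke90}, and its states play the role of the measured disks of \cite{BeBu25}. A second ingredient is needed to return from the limit to the original orbit. Pesin theory with singularities \cite{KaSt86} requires the logarithm of the distance to the switching manifold to be integrable, which we do not know. We replace this condition by an estimate that uses the continuity of $f$.

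The paper proceeds as follows. The results are stated in \S\ref{sec:results}. The chain and its limits are constructed in \S\ref{sec:chain}, and in \S\ref{sec:unstable} we identify the part of a limit that consists of unstable convex sets. In \S\ref{sec:shadow} we show that any convex set passing near one of these has a definite proportion of points with the same statistics. The main theorems are proved in \S\ref{sec:basins} and discussed in \S\ref{sec:conc}. Three auxiliary results are proved in Appendix \ref{app:proofs}.

%=====================================================================
\section{Main results}
\label{sec:results}

We set up itineraries in \S\ref{sub:itin}, and exponents and SRB measures in \S\ref{sub:srb}. The general criterion is given in \S\ref{sub:criterion}. It is specialised to one unstable direction in \S\ref{sub:one} and applied to the normal form in \S\ref{sub:bcnf}.

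\subsection{Itineraries}
\label{sub:itin}

Any finite number of pieces is allowed. Let $s_1,\ldots,s_q : \R^N \to \R$ be affine functions with unit gradients and distinct zero sets, and let $\Sigma$ be the union of these zero sets. The components of $\R^N \setminus \Sigma$ are called {\em cells}. Throughout, $f : \R^N \to \R^N$ is continuous and is affine on each cell. The matrices may be singular, and $L \ge 1$ is a bound for their norms. We write $x_t = f^t(x)$ and let $\cR$ be the set of points whose forward orbits avoid $\Sigma$.

The {\em symbol} of $x$ is the list of signs ($-$, $0$ or $+$) of $s_1(x),\ldots,s_q(x)$, and $\cP$ is the partition of $\R^N$ by symbols. For each element of $\cP$ fix a cell whose closure contains it, and let $Df$ be the matrix of that cell on that element. Put $Df^n(x) = Df(x_{n-1}) \cdots Df(x_0)$. The {\em cylinder} $\cP^n(x)$ is the set of points whose first $n$ symbols are those of $x$.

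Let $W = \cP^n(x)$, and suppose the first $n$ symbols of $y$ are obtained from those of $x$ by changing some signs to $0$. By induction on $n$, the map $f^n$ is affine on the segment $[x,y]$ and
\begin{equation}
[x,y) \subset W.
\label{eq:segment}
\end{equation}
Hence $W$ is convex, these points $y$ make up $\overline{W}$, and on $\overline{W}$ the map $f^n$ is affine with linear part $Df^n(x)$. In particular $Df^n(x)$ is the true derivative for Lebesgue almost every $x$. If $x \in \cR$ then $W$ is open.

\subsection{Lyapunov exponents and SRB measures}
\label{sub:srb}

Let $\sigma_1(A) \ge \cdots \ge \sigma_N(A)$ be the singular values of a matrix $A$, so that $\| \wedge^k A \| = \sigma_1(A) \cdots \sigma_k(A)$. The function
\begin{equation}
\Phi(A) = \max_{0 \le k \le N} \log \| \wedge^k A \| = \sum_{i=1}^N \log^+ \sigma_i(A)
\end{equation}
measures the largest expansion of volumes, and $\Phi(A A') \le \Phi(A) + \Phi(A')$. The {\em upper Lyapunov exponent} of $x$ is
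\begin{equation}
\bar{\chi}(x) = \limsup_{n \to \infty} \tfrac{1}{n} \log \| Df^n(x) \|.
\end{equation}

Let $\mu_{x,n} = \frac{1}{n} \sum_{t<n} \delta_{x_t}$. Weak limits of subsequences of $\mu_{x,n}$ are the {\em limit measures} of $x$. The {\em basin} $\cB(\nu)$ of a probability measure $\nu$ is the set of $x$ for which $\mu_{x,n} \to \nu$.

For any invariant probability measure the exponents $\lambda_i(x) = \lim \frac{1}{n} \log \sigma_i(Df^n(x)) \in [-\infty,\infty)$ exist almost everywhere, and we put $\lambda_{N+1} = -\infty$. For an ergodic measure $\nu$ they are constants $\lambda_i(\nu)$. If exactly $u$ of the exponents at $x$ are non-negative, let
\begin{equation}
\Theta(x) = \lambda_1(x) + \cdots + \lambda_{u-1}(x),
\end{equation}
with $\Theta(x) = 0$ if $u \le 1$. This is the volume growth rate with the weakest non-contracting direction left out.

A compact convex set $J$ is {\em unstable} if there are convex sets $J = J_0, J_{-1}, J_{-2}, \ldots$, with exponentially decreasing diameters, such that $f$ maps each $J_{-n-1}$ affinely and bijectively onto $J_{-n}$.

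\begin{definition}
An ergodic probability measure $\nu$ with $\nu(\Sigma) = 0$ is a {\em hyperbolic SRB measure of index $k \ge 1$} if $\lambda_k(\nu) > 0 > \lambda_{k+1}(\nu)$ and $\nu$ is an average of normalised $k$-dimensional volumes on $k$-dimensional unstable convex sets.
\end{definition}

Such sets are pieces of unstable manifolds, so this gives the usual absolute continuity along unstable manifolds. If $k = N$ then $\nu$ is absolutely continuous. We write $h(\nu)$ for the entropy of $\nu$.

\subsection{A criterion for SRB statistics}
\label{sub:criterion}

From now on $K$ is a compact set with $f(K) \subset K$. For example $K$ may be the set of all points whose forward orbits stay in a given closed ball.

\begin{theorem}
\label{th:main}
There is an at most countable family $\cN$ of hyperbolic SRB measures on $K$ with the following properties.
\begin{enumerate}
\item[(a)] If $\nu \in \cN$ has index $k$, then $h(\nu) = \lambda_1(\nu) + \cdots + \lambda_k(\nu)$, and $\cB(\nu)$ has positive Lebesgue measure.
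\item[(b)] For Lebesgue almost every $x \in K$ the following holds. Suppose $\mu_{x,n_i} \to \mu$ for some sequence $n_i \to \infty$, with
\begin{equation}
\mu(\Sigma) = 0, \qquad
\liminf_{i \to \infty} \tfrac{1}{n_i} \Phi \!\left( Df^{n_i}(x) \right) > \int \Theta \,d\mu .
\label{eq:criterion}
\end{equation}
Then $x \in \cB(\nu)$ for some $\nu \in \cN$, and if $\nu$ has index $k$,
\begin{equation}
\lim_{n \to \infty} \tfrac{1}{n} \log \| \wedge^k Df^n(x) \| = h(\nu).
\label{eq:conclusion}
\end{equation}
\end{enumerate}
\end{theorem}

The hypothesis concerns a single subsequence, and does not require $\mu$ to be ergodic or hyperbolic. It is also necessary, because any $x \in \cB(\nu)$ with (\ref{eq:conclusion}) satisfies (\ref{eq:criterion}).

The inequality in (\ref{eq:criterion}) is modelled on the $k^{\rm th}$ exponent of \cite{BeBu25}. Indeed, suppose that all invariant measures on $K$ have $\mu(\Sigma) = 0$ and $\lambda_{k+1} < 0$ almost everywhere. Let $\phi_p = \frac{1}{p} \max_{0 \le j < k} \log \| \wedge^j Df^p \|$. Subadditivity gives $\int \Theta \,d\mu \le \int \phi_p \,d\mu$, and $\phi_p$ is continuous $\mu$-almost everywhere. So (\ref{eq:criterion}) holds whenever, for some $p$,
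\[
\limsup_{n \to \infty} \frac{1}{n} \Big( \log \| \wedge^k Df^n(x) \| - \sum_{t<n} \phi_p(x_t) \Big) > 0.
\]
For $k = 1$ this is just $\bar{\chi}(x) > 0$.

Neither part of (\ref{eq:criterion}) can be dropped. The map $(s,y) \mapsto (\rho(y - 2|s|), \rho y)$ with $\frac{1}{2} < \rho < \frac{1}{\sqrt{2}}$ contracts area, and on the triangle $|s| \le y \le 1$ it has $\bar{\chi} \ge \log(2\rho) > 0$. Yet all these orbits converge to the origin, which lies on $\Sigma$. For the map $(s,y) \mapsto (1 - 2|s|, y)$, typical bounded orbits give equality in (\ref{eq:criterion}), and no basin of a compactly supported measure meets $|s| \le 1$ in positive area.

\subsection{One unstable direction}
\label{sub:one}

\begin{theorem}
\label{th:one}
Suppose that either
\begin{enumerate}
\item[(A)] every ergodic measure $\nu$ on $K$ has $\nu(\Sigma) = 0$ and $\lambda_2(\nu) < 0$, or
\item[(B)] $N = 2$ and $f$ is injective.
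\end{enumerate}
Then Lebesgue almost every $x \in K$ with $\bar{\chi}(x) > 0$ lies in the basin of some $\nu \in \cN$ of index one, and
\[
\lim_{n \to \infty} \tfrac{1}{n} \log \| Df^n(x) \| = \lambda_1(\nu) = h(\nu).
\]
Moreover, for each $\chi > 0$ only finitely many $\nu \in \cN$ have $h(\nu) \ge \chi$.
\end{theorem}

In particular, if $\bar{\chi}$ is bounded below by a positive constant on $K$, then finitely many basins cover almost all of $K$. Negative exponents are easier to deal with.

\begin{proposition}
\label{pr:periodic}
If some limit measure of $x \in K$ gives positive mass to $\{ y \in \cR : \lambda_1(y) < 0 \}$, then the orbit of $x$ converges to an asymptotically stable periodic solution.
\end{proposition}

Under (A), almost every orbit in $K$ is therefore of one of three types. It is {\em mode-locked}, meaning that it converges to a stable periodic solution; or it is {\em chaotic}, as described in Theorem \ref{th:one}; or it is {\em marginal}, meaning that $\bar{\chi}(x) \le 0$ while $\lambda_1 \ge 0$ almost everywhere for all its limit measures.

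\subsection{The normal form and shrinking points}
\label{sub:bcnf}

The condition $\mu(\Sigma) = 0$ is automatic for typical parameter values.

\begin{proposition}
\label{pr:generic}
In the parameter space of the normal form, and in that of all maps (\ref{eq:f}), there is a countable union $\mathcal{E}$ of proper algebraic hypersurfaces outside which no orbit meets $\Sigma$ more than $N$ times. Outside $\mathcal{E}$, every invariant probability measure has $\mu(\Sigma) = 0$.
\end{proposition}

Say that (\ref{eq:f}) is {\em area-contracting} if, for some $p$, every product $M$ of $p$ factors from $\{ A_L, A_R \}$ has $\| \wedge^2 M \| < 1$. This implies $\lambda_2 < 0$. For (\ref{eq:2d}) it means $|\delta_L|, |\delta_R| < 1$. Also (\ref{eq:2d}) gives an injective map when $\delta_L \delta_R > 0$. Applying Theorem \ref{th:one} to larger and larger balls gives the following.

\begin{corollary}
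\label{co:bcnf}
Suppose that (\ref{eq:f}) is area-contracting with parameter values outside $\mathcal{E}$, or that it is given by (\ref{eq:2d}) with $\delta_L \delta_R > 0$. Then $\frac{1}{n} \log^+ \| Df^n(x) \|$ converges for Lebesgue almost every $x$ with a bounded forward orbit. For almost every such $x$ with a positive limit, $x$ lies in the basin of a hyperbolic SRB measure whose entropy is this limit.
\end{corollary}

Near shrinking points the required contraction is present even when the map itself is not area-contracting. At an $\cS$-shrinking point with $\rho_{\rm max} < 1$, in the notation of \cite{Si18}, the matrix $M_{\cS}$ has a simple eigenvalue $1$ and its other eigenvalues have modulus at most $\rho_{\rm max}$. So $\wedge^2 M_{\cS}$ has spectral radius less than one, and the same is true for cyclic permutations of $\cS$. For a fixed $\Delta\ell \ge 0$, the words $\mathcal{G}^+[j,\Delta\ell]$ and $\mathcal{G}^+[j,\Delta\ell]^{\overline{0}}$ that define the return map of \cite{Si18} consist of a prefix of fixed length followed by $j - \Delta\ell$ copies of such a permutation. Their matrices therefore satisfy $\| \wedge^2 M \| \le \frac{1}{2}$ for all large $j$, uniformly near the shrinking point. Take finitely many of these words, and let $K$ be the set of points whose orbits stay in a given closed ball and follow a shift of a concatenation of them. Outside $\mathcal{E}$ the set $K$ satisfies (A). So the three-way classification above applies to these orbits of the $N$-dimensional map itself, with no approximation.

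%=====================================================================
\section{A Markov chain of convex measures}
\label{sec:chain}

We define the chain in \S\ref{sub:convex}, show in \S\ref{sub:balanced} that typical orbits give almost stationary measures, and pass to the limit in \S\ref{sub:limit}.

Choose a closed cube $Q$ with $K$ in its interior, and add the hyperplanes bounding $Q$ to $\Sigma$. This changes nothing inside $Q$, and it ensures that $\cP(x) \subset Q$ for all $x \in K$. Let $Q'$ be the convex hull of $Q \cup f(Q)$, let $d$ be its diameter, and let $m_0$ be normalised Lebesgue measure on $Q$.

\subsection{Convex measures}
\label{sub:convex}

Let $\cC$ be the set of compactly supported probability measures $m$ on $\R^N$ for which
\begin{equation}
m \!\left( tA + (1-t)A' \right)^{1/N} \ge t \,m(A)^{1/N} + (1-t) \,m(A')^{1/N}
\label{eq:concave}
\end{equation}
whenever $0 < t < 1$ and $A, A'$ are compact sets of positive measure. By the Brunn--Minkowski inequality, $m_0 \in \cC$. It follows directly from (\ref{eq:concave}) that $\cC$ is preserved by affine maps and by conditioning on closed convex sets, and that $\cC' = \{ m \in \cC : \supp m \subset Q' \}$ is weakly compact.

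Each $m \in \cC$ is log-concave. By Borell's theorem \cite{Bo75}, its support $J$ is convex and $m$ has a log-concave density with respect to volume on the affine hull of $J$. This density is bounded, and it is continuous and positive on the relative interior of $J$. Together with (\ref{eq:segment}) this shows that, for any cylinder $W$,
\begin{equation}
m(W) > 0 \quad \Longrightarrow \quad m(\overline{W}) = m(W).
\label{eq:closure}
\end{equation}
In this case the conditional measure $m_W$ belongs to $\cC$ and has support $\overline{J \cap W}$.

Let
\[
X = \{ (m,x) : m \in \cC,\ x \in \supp m \}, \qquad
X_K = \{ (m,x) \in X : m \in \cC',\ x \in K \}.
\]
Taking $A = J$ and $A'$ a tiny ball in (\ref{eq:concave}) shows that, for $(m,x) \in X_K$, the closed ball of radius $r \le d$ about $x$ has measure at least $(r/d)^N$. Hence $X_K$ is compact. Define
\begin{equation}
F(m,x) = \left( f_* m_{\cP(x)},\, f(x) \right), \qquad
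I_n(m,x) = -\log m \!\left( \cP^n(x) \right).
\end{equation}
If $m(\cP(x)) = 0$ we instead put $F(m,x) = (\delta_{f(x)}, f(x))$. Then $F(X_K) \subset X_K$. Provided the cylinders involved have positive measure, which is so for $m$-almost every $x$ and for all $x \in \cR$,
\begin{equation}
F^n(m,x) = \left( f^n_* m_{\cP^n(x)},\, x_n \right), \qquad
I_{n+p} = I_n + I_p \circ F^n.
\label{eq:cocycle}
\end{equation}
If $x \in \cR$ then $\cP^n(x)$ is open and, by (\ref{eq:closure}), its boundary is $m$-null. So $F$ and $I_n$ are continuous at every $(m,x) \in X_K$ with $x \in \cR$.

For a finite measure $\Pi$ on $\cC$ let $\hPi = \int \delta_m \times m \,d\Pi(m)$. Measures on $X$ of this form are called {\em fibred}. Writing $\bar{\phi}(m) = \int \phi(m,x) \,dm(x)$, a measure is fibred exactly when $\phi$ and $\bar{\phi}$ have the same integral for all bounded Borel $\phi$.

\subsection{Balanced sequences}
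\label{sub:balanced}

Let $M_p = p \log \#\cP$. For every $m$ we have $m \{ I_p > u \} \le e^{M_p - u}$, so
\begin{equation}
\int (I_p - M_p)^+ \,dm \le 1.
\label{eq:tail}
\end{equation}
We use the following countable family of {\em test functions}:
\[
\varphi(m) 1_W(x), \qquad I_p(m,x) 1_W(x), \qquad (I_p(m,x) - M_p)^+.
\]
Here $p \ge 1$, $W$ is a cylinder of length $p$, and $\varphi$ runs through a countable dense set of continuous functions on $\cC'$, extended by zero to $\cC$.

\begin{definition}
A weakly convergent sequence of probability measures $\hmu_i$ on $X_K$ is {\em $\chi$-balanced} if
\begin{enumerate}
\item[(i)] $F_* \hmu_i - \hmu_i \to 0$ in total variation,
\item[(ii)] $\int (\phi - \bar{\phi}) \,d\hmu_i \to 0$ for every test function $\phi$, and
\item[(iii)] $\liminf \int I_p \,d\hmu_i \ge p \chi$ for every $p \ge 1$.
\end{enumerate}
\end{definition}

\begin{lemma}
\label{le:balanced}
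For Lebesgue almost every $x \in K$ the following holds. If $n_i \to \infty$ and $\liminf \frac{1}{n_i} \Phi(Df^{n_i}(x)) \ge \chi$, then
$\hmu_i = \frac{1}{n_i} \sum_{t < n_i} \delta_{F^t(m_0,x)}$
has a $\chi$-balanced subsequence.
\end{lemma}

\begin{proof}
A convergent subsequence exists by compactness, and (i) is clear.

A test function $\phi$ depends only on $m$ and $\cP^p(x)$ for some $p$, and $\int \phi^2 \,dm$ is bounded uniformly in $m$. Consider the random variables $(\phi - \bar{\phi})(F^t(m_0,x))$ on $(Q,m_0)$. The $t^{\rm th}$ one is determined by $\cP^{t+p}(x)$ and, by (\ref{eq:cocycle}), has conditional mean zero given $\cP^t(x)$. Along each residue class of $t$ modulo $p$ they are thus martingale differences, bounded in $L^2$. The strong law of large numbers gives (ii) for almost every $x$.

The set $Q \cap \cP^n(x)$ is mapped into $Q'$ by an affine map with linear part $A = Df^n(x)$. Its width along the $j^{\rm th}$ right singular vector of $A$ is therefore at most $d / \max(1,\sigma_j(A))$. Hence
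\[
I_n(m_0,x) \ge \Phi(Df^n(x)) - \log \!\left( d^N / \vol Q \right).
\]
Since $I_1 \ge 0$, (\ref{eq:cocycle}) gives $\sum_{t<n} I_p \circ F^t \ge p (I_n - I_p)$, and (iii) follows.
\end{proof}

\subsection{Stationary limits}
\label{sub:limit}

Let $\hmu$ be the limit of a $\chi$-balanced sequence. Let $\Pi$ and $\mu$ be its $m$-marginal and $x$-marginal, and let $\hmu^0$ be its restriction to $\{ x \in \cR \}$. Since $f$ is continuous, $\mu$ is $f$-invariant. Let $\cA$ be the $\sigma$-algebra on $X$ generated by $m$ and the itinerary of $x$.

Call $\mu$ {\em tame} if for every $\ep > 0$ there are arbitrarily large $p$, and open sets $U$ meeting at most $e^{\ep p}$ cylinders of length $p$, with $\mu(\cR \cup U) > 1 - \ep$. If $\mu(\Sigma) = 0$ then $\mu(\cR) = 1$, so $\mu$ is tame with $U = \varnothing$. The more general notion is needed only for case (B) of Theorem \ref{th:one}.

\begin{lemma}
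\label{le:limit}
\begin{enumerate}
\item[(i)] $\hmu^0$ is $F$-invariant.
\item[(ii)] $\hmu^0(Y) \le \hPi(Y)$ for all $Y \in \cA$. In particular $\int I_1 \,d\hmu^0 \le \log \#\cP$.
\item[(iii)] If $\mu$ is tame, then $\int I_1 \,d\hmu^0 \ge \chi$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the portmanteau theorem: for bounded $\phi$, all limit points of $\int \phi \,d\hmu_i$ lie between the $\hmu$-integrals of the lower and upper semicontinuous envelopes of $\phi$.

(i) For continuous $\phi \ge 0$, the function $\phi \circ F$ is continuous where $x \in \cR$. So
\[
\int \phi \circ F \,d\hmu^0 \le \liminf \int \phi \circ F \,d\hmu_i = \int \phi \,d\hmu.
\]
Thus $F_* \hmu^0 \le \hmu$. As $F_* \hmu^0$ is carried by $\{ x \in \cR \}$ we have $F_* \hmu^0 \le \hmu^0$, and the total masses agree.

(ii) Let $W$ be a cylinder with no zero signs, so that $W$ is open. For continuous $\varphi \ge 0$,
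\[
\int \varphi(m) 1_W(x) \,d\hmu \le \liminf \int \varphi(m) \,m(W) \,d\hmu_i \le \int \varphi(m) \,m(\overline{W}) \,d\Pi.
\]
So $\hmu \{ m \in V,\, x \in W \} \le \int_V m(\overline{W}) \,d\Pi$ for all Borel $V \subset \cC'$. Because $x \in \supp m$, the left side is unchanged if we remove from $V$ those $m$ with $m(W) = 0$. By (\ref{eq:closure}) we may then replace $\overline{W}$ by $W$. The other cylinders are $\hmu^0$-null. So (ii) holds on a semiring that generates $\cA$, and hence on $\cA$.

(iii) By (\ref{eq:tail}) and the definition of a balanced sequence,
\begin{equation}
\liminf \int \min(I_p,M_p) \,d\hmu_i \ge p \chi - 1.
\label{eq:truncated}
\end{equation}
Take $\ep$, $p$ and $U$ as in the definition of tameness, and let $V$ be the union of the cylinders of length $p$ that meet $U$. Then
\[
\min(I_p,M_p) \le I_p 1_V(x) + \min(I_p,M_p) 1_{\R^N \setminus U}(x).
\]
The first term is a finite sum of test functions. For every $m$ its mean is a sum of at most $e^{\ep p}$ terms $-m(W) \log m(W)$, so is at most $\ep p + 1$. The upper semicontinuous envelope of the second term vanishes for $x \in U$, is at most $I_p$ for $x \in \cR$, and is at most $M_p$ elsewhere. Using (\ref{eq:truncated}), (i) and (\ref{eq:cocycle}),
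\[
p \chi - 1 \le \ep p + 1 + p \int I_1 \,d\hmu^0 + \ep M_p.
\]
Divide by $p$, let $p \to \infty$, and then let $\ep \to 0$.
\end{proof}

%=====================================================================
\section{Unstable convex sets}
\label{sec:unstable}

We keep the limit $\hmu$ of \S\ref{sub:limit}. In \S\ref{sub:rate} we equate its rate of information with a rate of volume growth. In \S\ref{sub:hyp} we describe the part on which this rate exceeds $\Theta$, and in \S\ref{sub:estimates} we derive the estimates used for shadowing.

\subsection{Information and volume growth}
\label{sub:rate}

Given $(m,x)$, let $J = \supp m$, let $k = \dim J$, and let $T$ be the linear subspace parallel to the affine hull of $J$. Let $J_n$ and $T_n$ be the same objects for $F^n(m,x)$. Then $J_n = f^n \big( \overline{J \cap \cP^n(x)} \big)$ and $T_n = Df^n(x) T$.

The dimension cannot increase along orbits, so by Lemma \ref{le:limit}(i) it is constant along $\hmu^0$-almost every orbit. Thus $D_n = Df^n(x)|_T$ is an isomorphism from $T$ to $T_n$. By the theorems of Kingman and Birkhoff, the limits
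\[
\gamma_j = \lim_{n \to \infty} \tfrac{1}{n} \log \sigma_j(D_n), \qquad
\bar{I} = \lim_{n \to \infty} \tfrac{1}{n} I_n
\]
exist $\hmu^0$-almost everywhere, and $\int \bar{I} \,d\hmu^0 = \int I_1 \,d\hmu^0$. Below, $\vol$ is $k$-dimensional volume.

\begin{lemma}
\label{le:rate}
At $\hmu^0$-almost every point we have $\gamma_1,\ldots,\gamma_k \ge 0$ and
\[
\bar{I} = \gamma_1 + \cdots + \gamma_k, \qquad \tfrac{1}{n} \log \vol J_n \to 0.
\]
\end{lemma}

\begin{proof}
The case $k = 0$ is trivial. If $x$ is in the relative interior of $J$, then
\begin{equation}
\log m(\cP^n(x)) - \log \vol(J \cap \cP^n(x)) \quad \text{is bounded in $n$}.
\label{eq:comparable}
\end{equation}
The upper bound holds because the density of $m$ is bounded. For the lower bound, shrink the convex set $J \cap \cP^n(x)$ towards $x$ by a fixed factor, so that it lies in a ball where the density is bounded away from zero.

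Property (\ref{eq:comparable}) defines a set in $\cA$ of full $\hPi$-measure. By Lemma \ref{le:limit}(ii) it holds $\hmu^0$-almost everywhere. Therefore
\begin{equation}
I_n = \log |\det D_n| - \log \vol J_n + O(1).
\label{eq:balance}
\end{equation}
The set $J_n$ lies in $Q'$ and in a translate of $D_n J$, so $\vol J_n \le d^k \min(1,\sigma_k(D_n))$. By recurrence, $\vol J_n$ is bounded away from zero along a subsequence. Evaluating the limits along this subsequence gives $\gamma_k \ge 0$ and $\bar{I} = \sum \gamma_j$. The last claim then follows from (\ref{eq:balance}).
\end{proof}

\subsection{The hyperbolic part}
\label{sub:hyp}

Let $B_n : T^\perp \to T_n^\perp$ be $Df^n(x)$ followed by orthogonal projection. With respect to $T \oplus T^\perp$ the cocycle is block triangular, with diagonal blocks $D_n$ and $B_n$. So its exponents $\lambda_j(x)$ are those of $D_n$ together with those of $B_n$. (The top exponent of a bounded block triangular cocycle is the largest top exponent of its diagonal blocks, cf.~\cite{FuKi83}; apply this to exterior powers.)

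Consider the invariant set
\begin{equation}
Z = \{ (m,x) : x \in \cR,\ \bar{I}(m,x) > \Theta(x) \}.
\end{equation}
By Lemma \ref{le:rate}, $\bar{I}$ is a sum of $k$ of the non-negative exponents at $x$. It can exceed $\Theta(x)$ only if all of them occur in the sum and none is zero. So, almost everywhere on $Z$,
\begin{equation}
k \ge 1, \qquad
\gamma_j = \lambda_j > 0 \ \ (j \le k), \qquad
\lim_{n \to \infty} \tfrac{1}{n} \log \| B_n \| = \lambda_{k+1} < 0.
\label{eq:hyperbolic}
\end{equation}
For the rest of \S\ref{sec:unstable} and \S\ref{sec:shadow} we assume $\hmu(Z) > 0$.

\begin{lemma}
\label{le:fibred}
The restriction of $\hmu$ to $Z$ is a fibred measure $\hPi_Z$. Every $F$-invariant function on $Z$ agrees almost everywhere with a function of $m$. Also $\Pi_Z$-almost every $m$ is normalised volume on its support.
\end{lemma}

\begin{proof}
Let $S \in \cA$ be the set where the diameter of $J \cap \cP^n(x)$ tends to zero. This diameter is at most $d/\sigma_k(D_n)$, so $S$ contains almost all of $Z$. On $S$ the point $x$ is determined by $m$ and the itinerary, so Borel subsets of $S$ belong to $\cA$.

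Let $Y \subset Z$ be invariant. By Lemma \ref{le:limit}(ii), $\hmu|_Y = g \hPi$ for an $\cA$-measurable function $g$ with $0 \le g \le 1$. Let $g_n$ be the conditional expectation of $g$ under $\hPi$ given $m$ and $\cP^n(x)$. Then $g_n \to g$ in $L^1(\hPi)$.

For a cylinder $W$ of length $n$, the map $F^n$ takes $\delta_m \times m_W$ to $\delta_{m'} \times m'$, where $m' = f^n_* m_W$. So $F^n_*(g_n \hPi)$ is fibred. Its total variation distance from $F^n_*(g \hPi) = \hmu|_Y$ tends to zero. Hence $\hmu|_Y$ is fibred, say equal to $\hPi_Y$. This applies in particular to $Y = Z$. For general $Y$ we get $1_Y = \frac{d\Pi_Y}{d\Pi_Z}(m)$ almost everywhere on $Z$, which proves the second claim.

Finally, let $\omega(m) \in [1,\infty]$ be the ratio of the supremum to the infimum of the density of $m$ on the relative interior of $J$. For $\hPi_Z$-almost every $(m,x)$ the density is continuous and positive at $x$, and the sets $J \cap \cP^n(x)$ shrink to $x$. So $\omega \circ F^n \to 1$. By invariance, $\omega = 1$ almost everywhere.
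\end{proof}

The $x$-marginal of $\hPi_Z$ is $f$-invariant and carried by $\cR$. So almost every $x$ lies in the basin of an ergodic measure $\nu$ on $K$ with $\nu(\Sigma) = 0$ and $\lambda_j(\nu) = \lambda_j(x)$. By Lemma \ref{le:fibred}, $\nu$ depends only on $m$. We write $\nu = \nu(m)$, so that $m(\cB(\nu(m))) = 1$ for $\Pi_Z$-almost every $m$.

\subsection{Estimates along typical orbits}
\label{sub:estimates}

Given $p \ge 1$ and $\delta > 0$, define three functions of $(m,x)$:
\begin{gather*}
a = \sigma_k(D_p), \qquad r = \tfrac{1}{2} L^{-p} \dist(x_p, \partial J_p), \\
b = \begin{cases} \max(\| B_p \|, e^{-p}), & \text{if the $\delta$-ball about $x$ lies in $\cP^p(x)$}, \\ L^p, & \text{otherwise}. \end{cases}
\end{gather*}
Here $\partial$ denotes the relative boundary. Since $f^p$ maps $\overline{J \cap \cP^p(x)}$ affinely and bijectively onto $J_p$, the disc of radius $r$ about $x$ in $x + T$ lies in $\cP^p(x)$. Let $a_t$, $b_t$ and $r_t$ be the values of these functions at $F^{tp}(m,x)$.

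\begin{lemma}
\label{le:estimates}
For $\hPi_Z$-almost every $(m,x)$ there are $p, C \in \mathbb{Z}^+$ and rationals $\delta, \ep > 0$ such that, for all $0 \le s \le t$,
\begin{equation}
a_s \cdots a_{t-1} \ge \frac{e^{-\ep t}}{C}, \qquad
b_s \cdots b_{t-1} \le C e^{\ep t} e^{-10 \ep (t-s)}, \qquad
r_t \ge \frac{e^{-\ep t}}{C}.
\label{eq:estimates}
\end{equation}
\end{lemma}

\begin{proof}
The function $\log |\det D_1|$ is bounded above and its Birkhoff averages converge to $\bar{I} \ge 0$, so it is integrable. Hence so is $\log \sigma_k(D_1)$. By Kingman's theorem and (\ref{eq:hyperbolic}), as $p \to \infty$,
\[
\tfrac{1}{p} \log \sigma_k(D_p) \to \lambda_k > 0, \qquad
\tfrac{1}{p} \log \max(\| B_p \|, e^{-p}) \to \max(\lambda_{k+1},-1) < 0
\]
in $L^1(\hPi_Z)$. The limits are invariant functions. So the same convergence holds after taking conditional expectations on the $F^p$-invariant sets. As $\delta \to 0$, the function $b$ decreases to $\max(\| B_p \|, e^{-p})$, because $\cP^p(x)$ is open.

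Thus, for almost every point, there are $p$, $\delta$ and $\ep$ such that $\frac{1}{t} \sum_{s<t} \log a_s$ has a positive limit and $\frac{1}{t} \sum_{s<t} \log b_s$ has a limit less than $-10\ep$. This gives the first two estimates.

Convex subsets of $Q'$ have bounded surface area. So for $\Pi_Z$-almost every $m$, the set of $x$ with $\dist(x,\partial J) \le \alpha \vol J$ has $m$-measure $O(\alpha)$, uniformly in $m$. By invariance and the Borel--Cantelli lemma, $\dist(x_n,\partial J_n) \ge n^{-2} \vol J_n$ for all large $n$. The third estimate now follows from Lemma \ref{le:rate}.
\end{proof}

%=====================================================================
\section{Shadowing}
\label{sec:shadow}

Lemma \ref{le:estimates} controls the distance from $x_t$ to $\Sigma$ only within the unstable set. That set could be almost parallel to $\Sigma$ and extremely close to it, so nearby orbits need not share the itinerary of $x$. In \S\ref{sub:tangential} we show that continuity makes this harmless. We then treat nearby $k$-dimensional discs in \S\ref{sub:discs} and general convex sets in \S\ref{sub:bodies}.

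\subsection{Tangential derivatives}
\label{sub:tangential}

\begin{lemma}
\label{le:tangential}
Let $x \in \cR$, let $T$ be a subspace, and suppose the disc of radius $r$ about $x$ in $x + T$ lies in $\cP^p(x)$. Then for every $y \in \R^N$,
\[
\left\| \left( Df^p(y) - Df^p(x) \right) \big|_T \right\| \le \frac{2 q p L^p}{r} \,|y - x|.
\]
\end{lemma}

\begin{proof}
By continuity, the matrices of two cells that share a facet in $\{ s_j = 0 \}$ differ by $c \,\nabla s_j^{\sf T}$ for a vector $c$ with $|c| \le 2L$. Any two cells are joined by a segment that crosses the hyperplanes separating them one at a time. So for any vector $v'$,
\[
\left| (Df(y_t) - Df(x_t)) v' \right| \le 2L \sum_j |\nabla s_j \cdot v'|,
\]
where the sum is over those $j$ with $s_j(x_t) s_j(y_t) \le 0$.

Let $t < p$ and $v' = Df^t(x) v$, where $v \in T$ is a unit vector. The function $s_j \circ f^t$ is affine and non-zero on the disc. So for $j$ in the sum,
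\[
r \,|\nabla s_j \cdot v'| \le |s_j(x_t)| \le |x_t - y_t| \le L^t |x - y|.
\]
The result follows from the identity
\[
Df^p(y) - Df^p(x) = \sum_{t<p} Df^{p-1-t}(y_{t+1}) \left( Df(y_t) - Df(x_t) \right) Df^t(x). \qedhere
\]
\end{proof}

\subsection{Nearby discs}
\label{sub:discs}

Fix a $\Pi_Z$-typical $m$, with support $J$ of dimension $k$, and let $\nu = \nu(m)$. Given an affine map $\psi$ from a convex set to $\R^N$, call a point $z$ {\em good for $\psi$} if
\begin{equation}
\psi(z) \in \cB(\nu), \qquad
\liminf_{n \to \infty} \tfrac{1}{n} \log \left\| \wedge^k \!\left( Df^n(\psi(z)) \,D\psi \right) \right\| \ge \lambda_1(\nu) + \cdots + \lambda_k(\nu).
\label{eq:good}
\end{equation}

\begin{proposition}
\label{pr:discs}
There are a $k$-simplex $\Delta \subset J$ and constants $\eta, c > 0$ with the following property. If $\psi : \Delta \to \R^N$ is affine and $|\psi(z) - z| \le \eta$ on $\Delta$, then the points that are good for $\psi$ occupy a proportion at least $c$ of $\Delta$.
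\end{proposition}

\begin{proof}
Choose a compact set $E \subset \cB(\nu)$ of positive volume, lying in the relative interior of a simplex $\Delta \subset J$. We require that (\ref{eq:estimates}) holds on $E$ with common constants $p, C, \delta, \ep$, and that $\frac{1}{n} \log |\det D_n| \to \lambda_1(\nu) + \cdots + \lambda_k(\nu)$ on $E$.

Let $g = f^p$. In this proof subscripts count iterates of $g$, so $x_t = g^t(x)$ and $T_t = Dg^t(x) T$. Let $A_t = Dg(x_t)|_{T_t}$ and $A_{(n)} = A_{n-1} \cdots A_0$. We write $\lesssim$ for inequalities up to a constant independent of $\eta$, $\psi$, $x \in E$ and all time indices, and we take $\eta$ sufficiently small. Put
\[
\delta_t = \sqrt{\eta} \,e^{-5 \ep t}, \qquad \rho_n = \eta \,e^{-10 \ep n}.
\]
By (\ref{eq:estimates}) we have $4 \delta_t < \min(\delta,r_t)$.

The composition of $\psi$ with orthogonal projection onto the affine hull of $J$ is $O(\eta)$-close to the identity. After reparametrising by it, we may assume that $\psi$ is defined on a fixed neighbourhood of $E$, that $\psi(z) - z \in T^\perp$, and that $\psi(z) - z$ and its derivative are $\lesssim \eta$. This changes volumes by a factor of at most two.

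\myStep{1} We first control the transverse direction. Fix $x \in E$ and write points near $x_t$ as $x_t + v_t + w_t$, with $v_t \in T_t$ and $w_t \in T_t^\perp$. Suppose $|v_t|, |w_t| \le \delta_t$. Since $g(x_t + v_t) = x_{t+1} + A_t v_t$, we have
\[
g(x_t + v_t + w_t) = x_{t+1} + A_t v_t + e_t^\parallel + e_t^\perp,
\]
where $e_t^\parallel \in T_{t+1}$ and $e_t^\perp \in T_{t+1}^\perp$ depend continuously on $(v_t,w_t)$. By the definition of $b$,
\[
|e_t^\parallel| \le L^p |w_t|, \qquad |e_t^\perp| \le b_t |w_t|.
\]
Given any $v_0,\ldots,v_{n-1}$ with $|v_t| \le \delta_t$, define $w_0 = \psi(x + v_0) - (x + v_0)$ and $w_{t+1} = e_t^\perp$. By induction and (\ref{eq:estimates}),
\begin{equation}
|w_t| \le b_0 \cdots b_{t-1} |w_0| \lesssim \eta \,e^{-9 \ep t},
\label{eq:w}
\end{equation}
and in particular $|w_t| \le \delta_t$.

\myStep{2} Next we find orbits that shadow $x$ up to time $n$. Let $v^* \in T_n$ with $|v^*| \le \rho_n$. With the data of Step 1, define $\tilde{v}_n = v^*$ and $\tilde{v}_t = A_t^{-1}(\tilde{v}_{t+1} - e_t^\parallel)$. By (\ref{eq:estimates}) and (\ref{eq:w}),
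\[
|\tilde{v}_t| \le \frac{\rho_n}{a_t \cdots a_{n-1}} + \sum_{s=t}^{n-1} \frac{L^p |w_s|}{a_t \cdots a_s} \lesssim \eta \,e^{-8 \ep t},
\]
so $|\tilde{v}_t| \le \delta_t$. By Brouwer's theorem the map $(v_t)_{t<n} \mapsto (\tilde{v}_t)_{t<n}$ has a fixed point. This fixed point is a true orbit of $g$, starting at $\psi(x + v_0)$, with $v_n = v^*$.

Let $G_n(x)$ be the set of $z$ such that the orbit of $y = \psi(z)$ satisfies
\begin{equation}
|y_t - x_t| \le 2 \delta_t \quad \text{for } 0 \le t \le n,
\label{eq:tube}
\end{equation}
and $|v_n| \le \rho_n$. We have shown that $z \mapsto v_n$ maps $G_n(x)$ onto the ball of radius $\rho_n$ in $T_n$.

\myStep{3} Now we bound the distortion along any orbit satisfying (\ref{eq:tube}). With respect to the splittings $T_t \oplus T_t^\perp$,
\[
Dg(y_t) = \begin{bmatrix} A_t + U_t & V_t \\ U'_t & V'_t \end{bmatrix}, \qquad
\| V_t \| \le L^p, \qquad \| V'_t \| \le b_t.
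\]
By Lemma \ref{le:tangential}, $U_t$ and $U'_t$ have norms at most some $\tau_t \lesssim \delta_t / r_t \lesssim \sqrt{\eta} \,e^{-4 \ep t}$.

We claim that $Dg^t(y) \,D\psi \,T$ is the graph of a linear map $\Gamma_t : T_t \to T_t^\perp$ whose norm $\theta_t$ satisfies $\theta_t \le \eta^{1/4} e^{-2 \ep t}$. This holds for $t = 0$, where $\theta_0 \lesssim \eta$. Suppose it holds at all times $s < t$, and let $\beta_s = (\tau_s + L^p \theta_s)/a_s$. Then $\beta_s \lesssim \eta^{1/4} e^{-\ep s}$, so $\sum_{s<t} \beta_s \le \frac{1}{4N}$. Hence $A_s + U_s + V_s \Gamma_s$ is invertible, and
\[
\Gamma_{s+1} = (U'_s + V'_s \Gamma_s)(A_s + U_s + V_s \Gamma_s)^{-1}, \qquad
\theta_{s+1} \le \frac{\tau_s + b_s \theta_s}{a_s (1 - \beta_s)}.
\]
Iterating, and using $\prod (1 - \beta_s) \ge \frac{1}{2}$ and (\ref{eq:estimates}),
\[
\theta_t \le 2 \theta_0 \frac{b_0 \cdots b_{t-1}}{a_0 \cdots a_{t-1}}
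+ 2 \sum_{s<t} \tau_s \frac{b_{s+1} \cdots b_{t-1}}{a_s \cdots a_{t-1}}
\lesssim \sqrt{\eta} \,e^{-8 \ep t} \sum_{s \le t} e^{6 \ep s}
\lesssim \sqrt{\eta} \,e^{-2 \ep t}.
\]
This proves the claim.

The $T_n$-component of $Dg^n(y) \,D\psi$ is the product of the maps $A_s + U_s + V_s \Gamma_s$. So its determinant $\mathcal{J}_n$ satisfies
\begin{equation}
\tfrac{1}{2} |\det A_{(n)}| \le |\mathcal{J}_n| \le 2 |\det A_{(n)}|.
\label{eq:jacobian}
\end{equation}
The map $z \mapsto v_n$ is piecewise-linear and has Jacobian $\mathcal{J}_n$ at almost every point of $G_n(x)$. By Step 2 and the area formula,
\begin{equation}
\vol G_n(x) \ge \tfrac{1}{2} \vol \left\{ v \in T : |A_{(n)} v| \le \rho_n \right\}.
\label{eq:volG}
\end{equation}

\myStep{4} Let $Y_n$ be the set of $z$ for which $y = \psi(z)$ satisfies (\ref{eq:tube}) for some $x \in E$. We bound $\vol Y_n$ from below.

Suppose $x, x' \in E$ and $G_n(x)$ meets $G_n(x')$. Then $|x_t - x'_t| \le 4 \delta_t < r_t$ for $t \le n$. By induction on $t$, the point $x'_t$ lies in $x_t + T_t$ and in $\cP^p(x_t)$. So $x$ and $x'$ lie in the same cylinder of length $np$ and have the same $A_{(n)}$. Comparing $T_n$-components gives $|A_{(n)}(x - x')| \le 2 \rho_n$.

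In each cylinder of length $np$ choose a maximal set of points of $E$ that are $3\rho_n$-separated in the norm $|A_{(n)} \,\cdot\,|$. The corresponding sets $G_n(x)$ are pairwise disjoint subsets of $Y_n$. The balls of radius $3 \rho_n$ about these points, in the same norms, cover $E$. So (\ref{eq:volG}) gives
\[
\vol Y_n \ge \tfrac{1}{2} \,3^{-k} \vol E.
\]

\myStep{5} The sets $Y_n$ are compact and decreasing, so their intersection satisfies the same bound. Let $z$ belong to it. By compactness of $E$ there is one $x \in E$ for which (\ref{eq:tube}) holds for all $n$. The $f$-orbits of $\psi(z)$ and $x$ are then asymptotic, so $\psi(z) \in \cB(\nu)$. The lower bound in (\ref{eq:jacobian}) gives the second condition in (\ref{eq:good}) along multiples of $p$. It extends to all times because $\| Df \| \le L$. So $z$ is good for $\psi$.
\end{proof}

\subsection{Nearby convex sets}
\label{sub:bodies}

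Let $z_0,\ldots,z_k$ be the vertices of $\Delta$. Let $\cU$ be the set of measures in $\cC'$ that give positive mass to the open ball of radius $\eta/2$ about each $z_j$. This set is open in $\cC'$. It contains $m$, and also normalised Lebesgue measure on $Q'$.

\begin{lemma}
\label{le:bodies}
There is $c' > 0$ with the following property. Let $\Omega \subset \R^N$ be bounded and convex, let $m_\Omega$ be normalised volume on $\Omega$, and let $H : \Omega \to Q'$ be affine with $H_* m_\Omega \in \cU$. Then the points that are good for $H$ have $m_\Omega$-measure at least $c'$.
\end{lemma}

\begin{proof}
Choose an affine map $\phi : \Delta \to \Omega$ with $|H(\phi(z_j)) - z_j| < \eta/2$ for each $j$. Let $\alpha = \min(1,\frac{\eta}{2d})$. For $y \in \Omega$ define $\phi_y : \Delta \to \Omega$ by $\phi_y(z) = (1-\alpha) \phi(z) + \alpha y$. Then $H \circ \phi_y$ is within $\eta$ of the inclusion of $\Delta$. If $z$ is good for $H \circ \phi_y$, then $\phi_y(z)$ is good for $H$. So by Proposition \ref{pr:discs}, for every $y$ the point $\phi_y(z)$ is good for $H$ for a proportion at least $c$ of the points $z \in \Delta$.

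By Fubini's theorem there is $z$ such that $\phi_y(z)$ is good for $H$ for a set of $y$ of $m_\Omega$-measure at least $c$. The map $y \mapsto \phi_y(z)$ is a homothety of ratio $\alpha$ from $\Omega$ into itself. So we can take $c' = c \,\alpha^N$.
\end{proof}

%=====================================================================
\section{SRB measures and their basins}
\label{sec:basins}

In \S\ref{sub:family} we define the family $\cN$ and show that every limit with $\hmu(Z) > 0$ produces a member of it. The two theorems are then proved in \S\ref{sub:proofs}.

\subsection{The family $\cN$}
\label{sub:family}

Let $\cN$ be the set of hyperbolic SRB measures $\nu$ on $K$ that satisfy Theorem \ref{th:main}(a) and have the following further property: $\nu$ is the $x$-marginal of an $F$-invariant fibred probability measure $\hPi_\nu$ on $X_K$, with $\int I_1 \,d\hPi_\nu = h(\nu)$, such that $\Pi_\nu$-almost every $m$ is normalised volume on its support. Basins are disjoint and have positive measure, so $\cN$ is at most countable.

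\begin{proposition}
\label{pr:family}
Let $\hmu$ be the limit of a balanced sequence, with $\hmu(Z) > 0$. Then there are $\nu \in \cN$ and an open set $\cU \subset \cC'$, with $\Pi(\cU) > 0$, for which the conclusion of Lemma \ref{le:bodies} holds.
\end{proposition}

\begin{proof}
Apply Lemma \ref{le:bodies} with $\Omega = Q'$ and $H$ the identity. It shows that $\cB(\nu(m))$ has positive Lebesgue measure for $\Pi_Z$-almost every $m$. So, outside a null set, $\nu(m)$ takes countably many values. Let $\nu$ be a value taken with positive measure, and let $\Pi_\nu$ be the normalised restriction of $\Pi_Z$ to $\{ m : \nu(m) = \nu \}$. Choose a typical $m$ in this set that lies in the support of $\Pi$. Its set $\cU$ has $\Pi(\cU) > 0$. It remains to show that $\nu \in \cN$.

The measure $\hPi_\nu$ is $F$-invariant. Its $x$-marginal is invariant and carried by $\cB(\nu)$, so equals $\nu$. By (\ref{eq:hyperbolic}) and Lemma \ref{le:fibred}, $\lambda_k(\nu) > 0 > \lambda_{k+1}(\nu)$ and $\nu$ is an average of normalised volumes on $k$-dimensional convex sets $J$.

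In the natural extension of $(F,\hPi_\nu)$, write $(m_{-n},x_{-n})$ for the backward orbit of a typical point. The closures of the sets $\supp m_{-n} \cap \cP^n(x_{-n})$ are mapped affinely and bijectively onto one another, ending with $J$. Their diameters are at most $d \,\| D_n(m_{-n},x_{-n})^{-1} \|$. By Kingman's theorem for the inverse map, this bound decays at the exponential rate $\lambda_k(\nu)$. So $J$ is unstable, and $\nu$ is a hyperbolic SRB measure.

By concavity of entropy and Lemma \ref{le:rate},
\[
h(\nu) \ge \lim_{n \to \infty} \tfrac{1}{n} H_\nu(\cP^n) \ge \lim_{n \to \infty} \tfrac{1}{n} \int I_n \,d\hPi_\nu = \int I_1 \,d\hPi_\nu = \lambda_1(\nu) + \cdots + \lambda_k(\nu).
\]
The reverse inequality is Ruelle's \cite{Ru78}, whose proof applies here. Partition $\R^N$ into small equal cubes. The number of cubes met by the $f^p$-image of the cube containing $x$ is uniformly bounded. For $x \in \cR$ and a fine enough partition it is at most $C_N e^{\Phi(Df^p(x))}$, where $C_N$ depends only on $N$. Hence $p \,h(\nu) \le \log C_N + \int \Phi(Df^p) \,d\nu$. Finally
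\begin{equation}
\lim_{p \to \infty} \tfrac{1}{p} \int \Phi(Df^p) \,d\nu = \lambda_1(\nu) + \cdots + \lambda_k(\nu).
\label{eq:PhiLimit}
\end{equation}
\end{proof}

\begin{lemma}
\label{le:saturated}
Let $\nu \in \cN$ and $x \in \cB(\nu)$. Then $\limsup \frac{1}{n} \Phi(Df^n(x)) \le h(\nu)$, and every point $x'$ with the same itinerary as $x$ belongs to $\cB(\nu)$.
\end{lemma}

\begin{proof}
The function $\Phi(Df^p)$ is bounded and continuous $\nu$-almost everywhere. By subadditivity the upper limit is at most $\frac{1}{p} \int \Phi(Df^p) \,d\nu$ for every $p$. Now use (\ref{eq:PhiLimit}).

Both orbits spend a vanishing fraction of their time outside $Q$. So the empirical measures of $(x,x')$ under $f \times f$ are tight. Let $\kappa$ be a limit of them. It is invariant, is supported in $Q \times Q$, and has first marginal $\nu$. For $\kappa$-almost every $(y,y')$ we have $y \in \cR$, and for each $n$ the two points lie in the closure of a common cylinder of length $n$. This cylinder must be $\cP^n(y)$, so
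\[
y'_n - y_n = Df^n(y)(y' - y).
\]
The left side is bounded. By recurrence it does not tend to zero unless $y' = y$. By Oseledets' theorem, and since $\nu$ has no zero exponent, $y' = y$ almost surely. So the second marginal of $\kappa$ is also $\nu$.
\end{proof}

\subsection{Proofs of the theorems}
\label{sub:proofs}

\begin{proof}[Proof of Theorem \ref{th:main}]
Part (a) holds by the definition of $\cN$.

\myStep{1} Let $G$ be the set of points $x$ that lie in the basin of some $\nu \in \cN$ and satisfy (\ref{eq:conclusion}). By Lemma \ref{le:saturated}, $G$ is a Borel set and membership of $G$ depends only on the itinerary. So $G$ is measurable with respect to the $\sigma$-algebra generated by the cylinders. By L\'evy's zero--one law, for almost every $x \in Q$,
\begin{equation}
m_0 \!\left( G \mid \cP^t(x) \right) \to 1_G(x) \quad \text{as } t \to \infty.
\label{eq:levy}
\end{equation}

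\myStep{2} Let $x \in K$ satisfy (\ref{eq:levy}) and Lemma \ref{le:balanced}, and let all its cylinders have positive volume. Suppose some balanced sequence of empirical measures of $(m_0,x)$ has a limit with $\hmu(Z) > 0$. We show that $x \in G$.

Take $\nu$ and $\cU$ from Proposition \ref{pr:family}. Since $\cU$ is open and $\Pi(\cU) > 0$, the first component of $F^t(m_0,x)$ lies in $\cU$ for infinitely many $t$. For each such $t$, apply Lemma \ref{le:bodies} with $\Omega = Q \cap \cP^t(x)$ and $H = f^t$. By (\ref{eq:good}) and the upper bound in Lemma \ref{le:saturated}, points that are good for $H$ belong to $G$. So $m_0(G \mid \cP^t(x)) \ge c'$ infinitely often, and (\ref{eq:levy}) gives $x \in G$.

\myStep{3} Suppose such an $x$ satisfies (\ref{eq:criterion}), and let $\chi$ be the lower limit appearing there. Lemma \ref{le:balanced} gives a $\chi$-balanced sequence whose limit has $x$-marginal $\mu$. Since $\mu(\Sigma) = 0$, we have $\hmu^0 = \hmu$, and by Lemma \ref{le:limit}(iii)
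\[
\int \bar{I} \,d\hmu \ge \chi > \int \Theta \,d\mu.
\]
Hence $\hmu(Z) > 0$, and Step 2 applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:one}]
We first note that every $\chi$-balanced sequence with $\chi > 0$ has a limit with $\hmu(Z) > 0$. In case (A), $\mu(\Sigma) = 0$ and $\Theta = 0$ almost everywhere. In case (B), Lemma \ref{le:planar} shows that $\mu$ is tame and that $\Theta = 0$ at $\hmu^0$-almost every point where $\bar{I} > 0$. In both cases Lemma \ref{le:limit}(iii) shows that $\bar{I} > 0$ on a set of positive $\hmu^0$-measure, and almost all of this set lies in $Z$.

Since $\Phi(A) \ge \log \| A \|$, Lemma \ref{le:balanced} provides such a sequence for almost every $x \in K$ with $\bar{\chi}(x) > 0$. By Step 2 above, $x \in G$. Every $\nu \in \cN$ has index one. In case (A) this is clear. In case (B) it follows from Lemma \ref{le:planar}(i), because $h(\nu,\cP) \ge \int I_1 \,d\hPi_\nu > 0$. This proves the first claim.

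Now suppose there are distinct $\nu_1, \nu_2, \ldots \in \cN$ with $h(\nu_i) \ge \chi$. The measures $\hPi_{\nu_i}$ are invariant and fibred, with $\int I_p \,d\hPi_{\nu_i} \ge p \chi$. So we may pass to a $\chi$-balanced subsequence. Take $\nu$ and $\cU$ from Proposition \ref{pr:family} for its limit. For large $i$ we have $\Pi_{\nu_i}(\cU) > 0$. So $\cU$ contains a measure $m'$ that is normalised volume on a convex set and has $m'(\cB(\nu_i)) = 1$. Lemma \ref{le:bodies}, with $H$ the inclusion of this set, gives $m'(\cB(\nu)) > 0$. Thus $\nu_i = \nu$ for all large $i$, a contradiction.
\end{proof}

%=====================================================================
\section{Discussion}
\label{sec:conc}

Consider a piecewise-linear homeomorphism of the plane, or an area-contracting map (\ref{eq:f}) with generic parameter values. We have shown that, apart from a null set of initial points, a positive Lyapunov exponent along a bounded orbit means what it is usually taken to mean. The orbit equidistributes on an attractor built from unstable segments, a set of initial points of positive volume does the same, and the exponent converges to the entropy. With more unstable directions the same is true under (\ref{eq:criterion}), and Theorem \ref{th:main} shows that this condition is the exact one.

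Piecewise-linearity enters in two ways. Cylinders are convex, so the conditional distributions form a compact family; this takes the place of Yomdin theory. Also the derivative jumps only in the direction normal to the switching manifold, so the cuts that cannot be controlled are the ones that hardly affect the unstable directions.

The results do not say for which parameter values the exponent is positive. In particular they do not locate the boundary of chaos near shrinking points, which was raised in \cite{Si18}. Nor do they describe marginal orbits, which include quasi-periodic ones and could include orbits with no limiting statistics. It would be interesting to know whether, for almost every parameter value of the normal form, $\bar{\chi} > 0$ alone suffices when there are several unstable directions. It would also be valuable to extend the theorems to the piecewise-smooth maps that (\ref{eq:f}) approximates.

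\appendix
%=====================================================================
\section{Additional proofs}
\label{app:proofs}

The use of convex stable sets and of the linear bound on multiplicities in the next lemma follows Buzzi \cite{Bu09}. We write $h(\nu,\cP)$ for entropy with respect to $\cP$.

\begin{lemma}
\label{le:planar}
Suppose $N = 2$ and $f$ is injective.
\begin{enumerate}
\item[(i)] If $\nu$ is an ergodic measure on $K$ with $h(\nu,\cP) > 0$, then $\nu(\Sigma) = 0$ and $\lambda_2(\nu) < 0$.
\item[(ii)] Every invariant probability measure $\mu$ on $K$ is tame.
\item[(iii)] For the limit of any balanced sequence, $\Theta = 0$ at $\hmu^0$-almost every point where $\bar{I} > 0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The sets $W^s(x) = \bigcap_n \cP^n(x)$, for $x \in K$, are convex subsets of $Q$, and any two are equal or disjoint. Each is $\nu$-null by the Shannon--McMillan--Breiman theorem. Only countably many have interior, so almost all have dimension at most one. The map $f$ takes $W^s(x)$ affinely and injectively onto $W^s(x_1) \cap f(\cP(x))$, so the dimension is constant almost everywhere.

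Positive entropy means that the symbol of $x$ is not almost surely a function of $W^s(x_1)$. If the dimension were zero, $W^s(x_1)$ would determine $x$. So $W^s(x)$ is almost surely a segment of length $\ell(x) > 0$. If $x \in \Sigma$ then $W^s(x)$ lies in one of the lines of $\Sigma$. A line contains only countably many disjoint segments, so $\nu(\Sigma) = 0$.

Let $a(x)$ be the factor by which $f$ stretches $W^s(x)$, and let
\[
\xi(x) = \log \ell(x_1) - \log \ell(x) - \log a(x) \ge 0.
\]
If $\xi = 0$ almost everywhere, then $\cP(x)$ is the unique $P \in \cP$ for which $W^s(x_1) \cap f(P)$ has positive length. This again contradicts positive entropy. So $\int \xi \,d\nu > 0$. As $\ell$ is bounded, Birkhoff's theorem gives $\limsup \frac{1}{n} \sum_{t<n} \log a(x_t) < 0$. Hence $\lambda_2(\nu) < 0$.

(ii) We use the following consequence of Markov's inequality. If a finite invariant measure has zero entropy with respect to $\cP$, then for all large $p$ all but $\ep$ of its mass lies in at most $e^{\ep p}$ cylinders of length $p$. This applies to the restriction of $\mu$ to the complement of $\cR$, because its ergodic components charge $\Sigma$ and so have zero entropy by (i).

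For each of these cylinders $W$, let $U_W$ be the set of points whose first $p$ symbols agree with those of $W$ in every non-zero sign. This is an open set containing $W$. By (\ref{eq:segment}), each cylinder in $U_W$ has $W$ in its closure.

Fix $x \in W$. Near $x$ each $f^t$ is injective and maps rays from $x$ to rays from $x_t$. So near $x$ the zero set of $s_j \circ f^t$ consists of at most two rays. Hence at most $4qp + 1$ cylinders of length $p$ have $x$ in their closure. The open set $U = \bigcup U_W$ thus meets at most $(4qp+1) e^{\ep p}$ cylinders, and $\mu(\cR \cup U) \ge 1 - \ep$. Since $\ep$ is arbitrary, $\mu$ is tame.

(iii) Let $Y$ be the invariant set on which $\bar{I} > 0$ and the ergodic component of $x$ has zero entropy with respect to $\cP$. By (i) it suffices to show that $\hmu^0(Y) = 0$. For large $p$, all but $\ep$ of the mass of $Y$ lies over a union $V$ of at most $e^{\ep p}$ cylinders of length $p$. By Lemma \ref{le:limit}(ii),
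\[
\hmu^0 \{ x \in V,\ I_p > 2 \ep p \} \le e^{\ep p} e^{-2 \ep p}.
\]
Letting $p \to \infty$ gives $\hmu^0(Y \cap \{ \bar{I} > 2\ep \}) \le \ep$. Now let $\ep \to 0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:periodic}]
The limit measure has an ergodic component $\nu$ with $\nu(\cR) = 1$ and $\lambda_1(\nu) < 0$, whose support lies in the $\omega$-limit set of $x$. Define $b$ as in \S\ref{sub:estimates} with $T = \{0\}$, so that $B_p = Df^p$. Then $g = f^p$ is $b(y)$-Lipschitz on the $\delta$-ball about $y$. For large $p$ and small $\delta$ we have $\int \log b \,d\nu < 0$.

So there is a $g$-recurrent point $y \in \supp \nu$ with $b(y) \cdots b(g^{t-1}(y)) \le C e^{-ct}$ for all $t$, where $C \ge 1$ and $c > 0$. By induction, $g^t$ is $C e^{-ct}$-Lipschitz on the closed ball of radius $\frac{\delta}{2C}$ about $y$. At a suitable large return time, $g^t$ is a contraction of this ball into its interior. Its fixed point lies on an asymptotically stable periodic solution that attracts the ball, and the orbit of $x$ enters the ball.
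\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:generic}]
Suppose the orbit of $x$ meets $\Sigma$ at times $0 = t_0 < \cdots < t_N$. Fix a word in $L$ and $R$ that it follows up to time $t_N$. Then $x_t = M_t x + P_t B$, where the entries of $M_t$ and $P_t$ are polynomials in the parameters that depend on the word. The $(N+1) \times (N+1)$ matrix with rows $\left( e_1^{\sf T} M_{t_j},\ e_1^{\sf T} P_{t_j} B \right)$ annihilates $(x,1)$, so its determinant vanishes. There are countably many choices of times and words. It therefore suffices to find one parameter value of the normal form at which none of these determinants is zero.

Take $A_L = A_R = A$ with distinct positive eigenvalues $\rho_1,\ldots,\rho_N$, none equal to $1$. Let $x^* = (I-A)^{-1} B$. Then $e_1^{\sf T} x^* = \pm 1/\det(I-A) \ne 0$. For $(x,\beta) \in \R^{N+1}$,
\[
e_1^{\sf T} \left( M_t x + \beta P_t B \right) = \beta \,e_1^{\sf T} x^* + e_1^{\sf T} A^t (x - \beta x^*) = c_0 + \sum_{i=1}^N c_i \rho_i^t,
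\]
with $c_0 = \beta \,e_1^{\sf T} x^*$. A non-trivial sum of $N+1$ distinct real exponentials has at most $N$ real zeros. So if this expression vanishes at $t_0,\ldots,t_N$, then all the $c_i$ vanish. This gives $\beta = 0$ and $e_1^{\sf T} A^t x = 0$ for all $t$. In the normal form the rows $e_1^{\sf T} A^t$ with $t < N$ are linearly independent, so $x = 0$. Thus the determinant is non-zero.

The final claim follows from the Poincar\'e recurrence theorem.
\end{proof}

\end{document}
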